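\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title[On the sharp area law for gapped systems]{On the sharp area law and its stability for gapped interacting systems in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a translation invariant gapped ground state of a finite-range quantum spin system on $\Z^2$. We assume that the entanglement entropy of finite sets is at most proportional to their boundary; by a recent theorem of OpenAI, this is automatic for limits of uniformly gapped unique ground states on squares or tori. We prove that the entropy of a dilated set $L\Lambda$ equals $L$ times an anisotropic perimeter of $\Lambda$, up to an error which is $O(L^{2/3})$ if $\partial\Lambda$ is piecewise convex or concave, and $O(1)$ if $\Lambda$ is a lattice polygon. For squares, and for all centrally symmetric convex lattice polygons, the error converges, so that the entropy has the form $aL-\gamma+o(1)$. The leading term is stable: it is the same for every gapped ground state that approaches the given one at infinity. No small parameter, solvability or frustration-freeness is assumed. With the upper bound as a hypothesis, the results also hold for interacting lattice fermions.
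\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The entanglement entropy of a region measures the correlations between its inside and its outside in a pure state. For ground states below a spectral gap it is expected to obey an area law. This phrase is used for two different statements. The weak one is an upper bound by a constant times the size of the boundary. The sharp one is an asymptotic formula: if a planar set $\Lambda$ is dilated by a large factor $L$, the entropy should be $aL+o(L)$, where $a$ is an integral over $\partial\Lambda$. Kitaev and Preskill \cite{KP} and Levin and Wen \cite{LW} go one order further and base the notion of topological entanglement entropy on the expansion
\begin{equation}\label{expansion}
S(L\Lambda)=aL-\gamma+o(1).
\end{equation}

For non-interacting fermions the sharp form is a theorem in many cases. For the Landau Hamiltonian it is due to Charles and Estienne \cite{CE} and to Leschke, Sobolev and Spitzer \cite{LSS}. Pfeiffer \cite{Pf} showed that the coefficient is unchanged by electric and magnetic perturbations that decay at infinity, following work of M\"uller and Schulte \cite{MS} on the free Fermi gas. For ergodic operators see \cite{EPS} and the survey \cite{PS}. All these proofs express the entropy through a one-particle projection. Pfeiffer attributes the stability in the magnetic case to the spectral gaps and the decay of the eigenfunctions. This raises the question whether a gap enforces a sharp and stable area law also when the particles interact.

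For interacting systems, the general results concern the upper bound. It was proved for chains by Hastings \cite{Ha}, and it is preserved along gapped paths \cite{VMV}. A nearly linear bound for locally gapped frustration-free planar models is in \cite{AAG}. Recently, a preprint of OpenAI \cite{OAI} established the linear bound for all unique gapped ground states on finite planar domains. An upper bound does not imply that $S(L\Lambda)/L$ converges, and it leaves room for terms such as $\sqrt L$ or $\ln L$ in \eqref{expansion}. That expansion is supported by solvable models and by a locality ansatz \cite{GTV}. In current work it is still assumed \cite{LvL} or described as heuristic \cite{KKR}. We are not aware of a proof for general gapped systems, even for the leading term.

In this paper, we pass from the upper bound to the sharp law for translation invariant gapped ground states on $\Z^2$. Our main result is Theorem~\ref{main}. It identifies $a$ as a perimeter, shows that the remainder is bounded for lattice polygons, and proves \eqref{expansion} for the convex centrally symmetric ones. Theorem~\ref{stable} is the interacting lattice counterpart of the stability result in \cite{Pf}. The upper bound is an explicit hypothesis in these theorems, and \cite{OAI} is used only to verify it in Corollary~\ref{cor}. We treat the von Neumann entropy only; R\'enyi entropies of index below one can violate even the upper bound in gapped systems \cite{Ku}. The constant $\gamma$ depends on the shape, and we do not claim that it is an invariant of the phase, compare \cite{WDC}.

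Our proof rests on Theorem~\ref{cones}, which bounds the mutual information of two cones with a common apex uniformly in their length. As explained in Section~\ref{ansatz}, this makes the entropy additive along the boundary, with a bounded error for each cut. To prove Theorem~\ref{cones}, we first obtain the leading order for unions of large squares, and then improve $o(L)$ to $O(1)$ by an induction over scales.

Several ingredients have precedents. The concentration of the entanglement spectrum was shown in \cite{AHS,OAI}, and its combination with clustering goes back to \cite{BH}. The principle that a gap turns a sublinear mutual information into a very small one appears in \cite{OAI}, together with sublinear bounds across collars. We need a version with a buffer of varying width, which we prove by a different argument, using two copies and a Gaussian filter as in \cite{Ha}. The quantity that we track is that of axiom A1 in \cite{SKK}. Lemma~\ref{bars} is modelled on trade-off bounds for locally correctable codes \cite{FHKK}, and concavity arguments based on strong subadditivity are classical, see \cite{Ca}.

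\section{Notations and preliminaries}\label{prelim}

We write $|x|$ for the maximum norm on $\R^2$, and all distances refer to it. Points of $\Z^2$ are called sites. A \emph{region} is a set of sites which is finite or has finite complement. For a region $X$, we put $X^c=\Z^2\setminus X$ and $X^{+r}=\{y\in\Z^2:\dist(y,X)\le r\}$, and $\partial X$ is the set of nearest-neighbour edges between $X$ and $X^c$. For $r\in\{1,2,4,\dots\}$, an \emph{$r$-box} is the set of sites in a square $rj+[0,r)^2$ with $j\in\Z^2$. The letter $C$ denotes constants that may change from line to line.

Each site carries the space $\mathbb C^q$. The Hamiltonian is a formal sum $H=\sum_Zh_Z$ of self-adjoint terms supported in finite sets $Z$, with $\|h_Z\|\le1$ and $h_Z=0$ if $\operatorname{diam}Z>R_0$. It generates a dynamics $\tau_t$ on the quasi-local algebra.

\begin{definition}
A state $\omega$ is a \emph{gapped ground state} of $H$ if there is a $\Delta>0$ such that
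\begin{equation}\label{gap}
\omega(O^*[H,O])\ge\Delta\big(\omega(O^*O)-|\omega(O)|^2\big)
\end{equation}
for all local operators $O$.
\end{definition}

In the GNS representation, with cyclic vector $\Omega$, the dynamics is then implemented by an operator, again called $H$, with $H\Omega=0$ and $H\ge\Delta(1-|\Omega\rangle\langle\Omega|)$. The spectral projections of $H$ lie in the weak closure of the local operators \cite[Section 5.3.3]{BR}, so the representation is irreducible. Hence every partition of $\Z^2$ into finitely many regions factorizes the Hilbert space. Let $\rho_X$ be the reduced density matrix of $\Omega$ on a region $X$, and
\[
S(X)=-\tr\rho_X\ln\rho_X=S(X^c).
\]
For $\Lambda\subset\R^2$ we put $S(\Lambda)=S(\Lambda\cap\Z^2)$. For disjoint regions we use
\begin{gather*}
S(A|U)=S(A\cup U)-S(U),\\
I(A:B|U)=S(A|U)-S(A|U\cup B),\qquad I(A:B)=I(A:B|\emptyset).
\end{gather*}

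\begin{proposition}\label{facts}
For disjoint regions the following properties hold.
\begin{description}
\item[Strong subadditivity] $I(A:B|U)\ge0$. In particular, $I(A:B)$ increases with $A$ and $B$.
\item[Chain rule] $I(A\cup A':B)-I(A:B)=I(A':B|A)\le I(A':A\cup B)$.
\item[Duality] $I(A:B|U)=I(A:B|U')$ if $A,B,U,U'$ partition $\Z^2$.
\item[Single sites] Adding a site to $A$ changes $S(A)$ by at most $\ln q$, and $I(A:B)$ by at most $2\ln q$.
\item[Near additivity] If $Y_i\subset N_i$ for $i=1,\dots,k$ and $N=\bigcup_iN_i$, then
\[
0\le\sum_iS(Y_i)-S\Big(\bigcup_iY_i\Big)\le\sum_iI(N_i:N\setminus N_i).
\]
\item[Exhaustion] For finite $A$, $I(A:B)$ is the supremum of $I(A:B_0)$ over finite $B_0\subset B$.
\item[Continuity] If a state on finite sets $A\cup B$ is within trace norm $\delta$ of a product state, then in this state $I(J:B|A\setminus J)\le C|J|\sqrt\delta$ for every $J\subset A$.
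\end{description}
\end{proposition}

Continuity is the inequality of Alicki and Fannes in the form of \cite{Wi}. The other statements are standard, see \cite{OP}. We also need two consequences of the Lieb--Robinson bound.

\begin{proposition}\label{locality}
There are $C,\mu,v>0$, depending only on $q,R_0,\Delta$, with the following properties.
\begin{enumerate}
\item[(a)] If $O_1,O_2$ are supported in disjoint finite sets $A,B$, then
\[
|\omega(O_1O_2)-\omega(O_1)\omega(O_2)|\le C|A|\,\|O_1\|\|O_2\|e^{-\mu\dist(A,B)}.
\]
\item[(b)] Let $A\subset A'$ and $B\subset B'$ be finite, with $A'\cap B'=\emptyset$. Put $D(x)=\dist(x,A'^c)$ for $x\in A$, and $D(x)=\dist(x,B'^c)$ for $x\in B$. Let $\tau'_t$ be generated by the terms $h_Z$ with $Z\subset A'$ or $Z\subset B'$. Then every $O$ supported in $A\cup B$ satisfies
\[
\|\tau_t(O)-\tau_t'(O)\|\le C\|O\|e^{v|t|}\sum_{x\in A\cup B}e^{-\mu D(x)}.
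\]
\end{enumerate}
\end{proposition}

Part (a) is the exponential clustering theorem \cite{HK,NS}. Part (b) follows from Duhamel's formula and the Lieb--Robinson bound \cite{NOS}, because each omitted term $h_Z$ has $\dist(x,Z)\ge D(x)-R_0$ for all $x\in A\cup B$.

\section{Setting and main result}\label{results}

We consider gapped ground states with the following two properties, for all finite $X\subset\Z^2$:
\begin{align}
S(X+x)&=S(X)\quad\text{for all }x\in\Z^2,\tag{T}\\
S(X)&\le C_0|\partial X|.\tag{A}
\end{align}
Condition (T) only asks for translation invariance up to on-site unitaries. It therefore allows for a constant magnetic field. A linear change of coordinates in $GL_2(\Z)$ preserves all our assumptions, with different constants.

Let $z\in\Z^2$ be primitive, and choose $u\in\Z^2$ with $\det(z,u)=\pm1$. The entropy per period of a strip of $w$ lattice lines is
\[
f_z(w)=\lim_{b\to\infty}\frac1b\,S\big(\{iz+ju: i,j\in\Z,\ 0\le i<b,\ 0\le j<w\}\big).
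\]
The limit exists by subadditivity and does not depend on $u$. The function $f_z\ge0$ is concave by strong subadditivity and (T), hence non-decreasing, and it is bounded by (A). We define
\begin{equation}\label{sigma}
\sigma(z)=\tfrac12\lim_{w\to\infty}f_z(w),\qquad\sigma(mz)=|m|\,\sigma(z)\quad(m\in\Z).
\end{equation}

\begin{definition}
A set $\Lambda\subset\R^2$ is \emph{admissible} if it is the closure of a bounded open set with Lipschitz boundary, and $\partial\Lambda$ consists of finitely many arcs that meet only in their endpoints, each of which is the graph, over one of the coordinate axes, of a convex or concave function with Lipschitz constant at most one. It is a \emph{lattice polygon} if all arcs are segments with endpoints in $\Z^2$.
\end{definition}

All convex bodies are admissible, as are all Lipschitz domains with piecewise analytic boundary. We put $\Per_\sigma(\Lambda)=\int_{\partial\Lambda}\sigma(\mathsf t)\,ds$, where $\mathsf t$ is the unit tangent and $ds$ is arc length. For a lattice polygon this is the sum of $\sigma$ over the edge vectors.

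\begin{theorem}\label{main}
Let $\omega$ be a gapped ground state that satisfies \textup{(T)} and \textup{(A)}. Then $\sigma$ extends to a seminorm on $\R^2$, and the following holds as $L\to\infty$.
\begin{enumerate}
\item[(i)] For every admissible set $\Lambda$,
\[
S(L\Lambda)=L\Per_\sigma(\Lambda)+O(L^{2/3}).
\]
\item[(ii)] For every lattice polygon $P$ and integer $L$,
\[
S(LP)=L\Per_\sigma(P)+O(1).
\]
\item[(iii)] If $P$ is also convex and centrally symmetric, there is a $\gamma(P)\in\R$ with
\[
S(LP)=L\Per_\sigma(P)-\gamma(P)+o(1).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The seminorm vanishes identically only for product states. Indeed, let $\sigma(e_1)=0$, and let $X,Y$ be finite sets on opposite sides of a horizontal line. Place $n$ copies of this pair in a row with period $p$. By clustering, continuity and near additivity, the copies of $X$ have mutual information at least $n(I(X:Y)-\epsilon_p)$ with a rectangle that contains the copies of $Y$, where $\epsilon_p\to0$ as $p\to\infty$. This rectangle has entropy $o(n)$. Hence $I(X:Y)=0$, and the same argument applies to vertical lines.
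\end{remark}

\begin{theorem}\label{stable}
Let $\omega$ be as in Theorem~\ref{main}. Let $\omega'$ be a gapped ground state of another Hamiltonian $H'$ of finite range, with entropy function $S'$. Assume that
\begin{equation}\label{asym}
\lim_{|x|\to\infty}S'(X+x)=S(X)\quad\text{for every finite }X.
\end{equation}
Then $S'(L\Lambda)=L\Per_\sigma(\Lambda)+o(L)$ for every admissible $\Lambda$.
\end{theorem}

\begin{remark}
We assume neither (A) for $\omega'$, nor a rate in \eqref{asym}, nor a gapped path from $H$ to $H'$. Suppose, for example, that $H$ is translation invariant, that $\omega$ is its only gapped ground state, and that $\|h'_Z-h_Z\|\to0$ as $Z$ moves to infinity. Then \eqref{asym} holds for every gapped ground state $\omega'$ of $H'$, because each weak-$*$ limit of distant translates of $\omega'$ satisfies \eqref{gap} for $H$.
\end{remark}

Condition (A) can be removed with the help of the following result.

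\begin{proposition}[{\cite[Theorem 1.1]{OAI}}]\label{openai}
For all $q,R,h,\Delta$ there is a constant $C$ with the following property. Let a Hamiltonian on a finite induced subgraph of $\Z^2$, with local dimension $q$, be a sum of terms of norm at most $h$, one for each support of graph diameter at most $R$. If it has a unique ground state and a gap of at least $\Delta$, then the entropy of every set of sites is at most $C$ times the number of edges that leave this set.
\end{proposition}

\begin{corollary}\label{cor}
Let $H$ be translation invariant and of finite range. Suppose that on a sequence of tori $(\Z/n\Z)^2$ with $n\to\infty$ it has a unique ground state and a gap of at least $\Delta>0$. Then the conclusions of Theorems~\ref{main} and~\ref{stable} hold for every weak-$*$ limit point $\omega$ of these ground states. The same is true with squares in place of tori, provided that $\omega$ satisfies \textup{(T)}.
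\end{corollary}

The proof is in Appendix~\ref{appA}. Appendix~\ref{appB} extends the theorems to fermions. We now state the key estimate, which is proved in Section~\ref{last}. For a finite non-empty set $V\subset\R^2$, put $d_V(x)=\dist(x,V)$.

\begin{definition}
Let $0<\theta\le1$. Two disjoint regions $A,B$ are \emph{$(\theta,V)$-separated} if $|x-y|\ge\theta\max(d_V(x),d_V(y))$ for all $x\in A$ and $y\in B$.
\end{definition}

It suffices to check $|x-y|\ge\theta d_V(x)$, at the price of halving $\theta$. The basic example is a pair of cones with a common apex and a positive angle between them.

\begin{theorem}\label{cones}
Consider a state $\omega$ as in Theorem~\ref{main}, or a state $\omega'$ as in Theorem~\ref{stable}. For all $\theta$ and $n$ there is a constant $C$ such that
\[
I(A:B)\le C
\]
whenever $A$ and $B$ are $(\theta,V)$-separated for a set $V$ of at most $n$ points.
\end{theorem}

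\section{The Ansatz for the proof of Theorems~\ref{main} and~\ref{stable}}\label{ansatz}

In this section we derive the main results from Theorem~\ref{cones} and from the following proposition, which is also proved in Section~\ref{last}. The perimeter of a union of boxes is that of the union of the corresponding squares.

\begin{proposition}\label{leading}
Let $\omega$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item[(a)] Every union $X$ of $k$ $r$-boxes satisfies $|S(X)-\Per_\sigma(X)|\le k\cdot o(r)$, where the term $o(r)$ does not depend on $X$ or $k$.
\item[(b)] For every primitive $z$ there is a constant $C$ with $0\le2\sigma(z)-f_z(w)\le Cw^{-2}$.
\end{enumerate}
\end{proposition}

The first step is to distribute the entropy of a set over patches that cover its boundary. For regions $X$ and $N$, put
\[
E(X,N)=\tfrac12I(N\cap X:N\setminus X).
\]

\begin{lemma}\label{patch}
Let $X$ be finite, and let $N_1,\dots,N_k$ be disjoint regions with union $N$. Then
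\[
\Big|S(X)-\sum_iE(X,N_i)\Big|\le I(X\setminus N:X^c)+I(X:X^c\setminus N)+\sum_iI(N_i:N\setminus N_i).
\]
\end{lemma}

\begin{proof}
Put $X_-=N\cap X$ and $X_+=N\setminus X$. We have $2S(X)=I(X:X^c)$. By the chain rule and duality,
\begin{align*}
I(X:X^c)-I(X_-:X^c)&=I(X\setminus N:X^c|X_-)=I(X\setminus N:X^c),\\
I(X_-:X^c)-I(X_-:X_+)&=I(X_-:X^c\setminus N|X\setminus N)\le I(X:X^c\setminus N).
\end{align*}
Both differences are non-negative. Near additivity, applied to $X_-$, $X_+$ and $N$, shows that $I(X_-:X_+)$ differs from $2\sum_iE(X,N_i)$ by at most $2\sum_iI(N_i:N\setminus N_i)$.
\end{proof}

\begin{definition}
An \emph{interface} $\Gamma$ is the graph $y=\varphi(s)$, $a\le s\le b$, of a $1$-Lipschitz function over one of the coordinate axes, together with an assignment of each site on the graph to the upper or the lower side. All other sites with $a<s<b$ belong to the side on which they lie. The \emph{lens} of slope $\kappa$ is
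\[
N_\kappa(\Gamma)=\{(s,y)\in\Z^2: a<s<b,\ |y-\varphi(s)|\le\kappa\min(s-a,b-s)\}.
\]
For a finite set $N$ of sites with $a<s<b$, let $E(\Gamma,N)$ be half the mutual information between its upper and lower part. We put $E(\Gamma)=E(\Gamma,N_1(\Gamma))$.
\end{definition}

The next two lemmas hold for both states in Theorem~\ref{cones}.

\begin{lemma}\label{additive}
The following bounds hold uniformly in the interface $\Gamma$.
\begin{enumerate}
\item[(a)] If $0<\kappa\le1$ and $N_\kappa(\Gamma)\subset N\subset N_2(\Gamma)$, then $|E(\Gamma,N)-E(\Gamma)|\le C_\kappa$.
\item[(b)] If $\Gamma$ is cut at any point into $\Gamma_1$ and $\Gamma_2$, then $|E(\Gamma)-E(\Gamma_1)-E(\Gamma_2)|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the lower part of $N_4(\Gamma)$, and let $N_0=N_3(\Gamma)^c$. We apply Lemma~\ref{patch} to $X$ with the patches $N_0,N$, and with the patches $N_0,N_1(\Gamma_1),N_1(\Gamma_2)$. Let $V$ consist of the endpoints of $\Gamma$ and, in the second case, the cutting point.

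The coordinates $(s,u)=(s,y-\varphi(s))$ distort distances by at most a factor of two, and they turn the lenses into rhombi. Put $d(s)=\min(s-a,b-s)$. A site of $N_j(\Gamma)$, $j=2,3$, has $d_V\le Cd(s)$, and its distance from $N_{j+1}(\Gamma)^c$ is at least $d(s)/C$. A site that lies in no patch has $d_V\le C_\kappa|u|$, and its distance from the other side of $\Gamma$ is at least $|u|/2$. The distance between a site of $N_1(\Gamma_1)$ and one of $N_1(\Gamma_2)$ is at least the difference of their abscissae, which bounds the distance of either from the cutting point.

Hence all pairs in Lemma~\ref{patch} are $(\theta,V)$-separated, where $\theta$ depends only on $\kappa$. By Theorem~\ref{cones}, both $E(\Gamma,N)$ and $E(\Gamma_1)+E(\Gamma_2)$ equal $S(X)-E(X,N_0)$ up to a bounded error. This includes the choice $N=N_1(\Gamma)$, and both claims follow.
\end{proof}

\begin{lemma}\label{global}
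Let $\Lambda$ be admissible, with arcs $\Gamma_1,\dots,\Gamma_k$. Let $X\subset L\Lambda$ be a set of sites that contains all sites in the interior of $L\Lambda$. Assign the sites on $L\Gamma_i$ to the inner side if and only if they belong to $X$. Then, uniformly in $L$ and $X$,
\[
S(X)=\sum_iE(L\Gamma_i)+O(1).
\]
\end{lemma}

\begin{proof}
Let $V$ be the set of endpoints of the arcs $L\Gamma_i$. Since $\partial\Lambda$ is Lipschitz, points $x,y$ on different arcs satisfy $|x-y|\ge d_V(x)/C$, with $C$ independent of $L$. For small $\kappa$ and $\theta$, the lenses $N_\kappa(L\Gamma_i)$ are therefore pairwise $(\theta,V)$-separated, and the intersection of $X$ with each lens is one of its two sides. A site $x$ outside all lenses has distance at least $d_V(x)/C$ from $\partial(L\Lambda)$, and hence from all sites on the other side. Now apply Lemma~\ref{patch}, Theorem~\ref{cones} and Lemma~\ref{additive}(a).
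\end{proof}

From now on, the state is $\omega$ unless we say otherwise.

\begin{lemma}\label{segment}
There is a constant $C$ such that $|E(\Gamma)-\sigma(e)|\le C$ whenever $\Gamma$ is a segment $[x,x+e]$ with $x,e\in\Z^2$, all of whose sites are assigned to the same side.
\end{lemma}

\begin{proof}
Fix a primitive vector $z$, the axis and the side. By (T), the value $E_n=E([x,x+nz])$ does not depend on $x$. Lemma~\ref{additive}(b) gives $|E_{n+m}-E_n-E_m|\le C$, with $C$ independent of $z$. Thus $\alpha=\lim E_n/n$ exists. From $|E_{kn}-kE_n|\le kC$ we get $|E_n-n\alpha|\le C$.

To identify $\alpha$, choose $u$ with $\det(z,u)=\pm1$ that points to the given side, and let $X_{a,b}=\{iz+ju:0\le i<a,\ 0\le j<b\}$. On both edges parallel to $z$, this set assigns the sites to the given side. By Lemma~\ref{global},
\[
S(X_{2r,r})-S(X_{r,r})=2(E_{2r}-E_r)+O(1)=2r\alpha+O(1).
\]
By Proposition~\ref{leading}(a) in the basis $(z,u)$, the left side is $2r\sigma(z)+o(r)$. Hence $\alpha=\sigma(z)$.
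\end{proof}

\begin{lemma}\label{sweep}
Let $z$ be primitive. Suppose that the finite set $Y$ meets exactly $w$ consecutive lattice lines parallel to $z$, each in a string of consecutive sites. Then
\[
S(Y\cup(Y+z))-S(Y)\ge f_z(w).
\]
\end{lemma}

\begin{proof}
Put $Y_t=\bigcup_{i=0}^t(Y+iz)$. For $t\ge1$, the sets $Y_t$ and $Y_t+z$ have union $Y_{t+1}$ and intersection $Y_{t-1}+z$. So $t\mapsto S(Y_t)$ is concave. Its asymptotic slope is $f_z(w)$, and this is a lower bound for each increment.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (ii) follows from Lemmas~\ref{global} and~\ref{segment}.

\emph{The seminorm.} Let $\det(z,u)=\pm1$ and $m\ge1$, and consider
\[
T_j=\{iz+ku: i,k\in\Z,\ i,k\ge0,\ i+mk\le j\}.
\]
We have $T_j\cap(T_j+z)=T_{j-1}+z$. Strong subadditivity and Lemma~\ref{sweep} give
\[
S(T_j)-S(T_{j-1})\ge S(T_j\cup(T_j+z))-S(T_j)\ge f_z(\lfloor j/m\rfloor+1).
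\]
Hence $S(T_{mL})\ge2mL\sigma(z)-o(L)$. But $T_{mL}$ is the dilation by $L$ of the triangle with vertices $0,mz,u$. By (ii),
\begin{equation}\label{triangle}
\sigma(u)+\sigma(mz-u)\ge\sigma(mz).
\end{equation}

By Farey subdivision, any finite set of rational directions is part of a division of the plane into acute cones, each of which is spanned by a basis of $\Z^2$. Three consecutive primitive generators $u,z,u'$ satisfy $u+u'=mz$ with an integer $m\ge1$. Consider the function that is linear on each cone and agrees with $\sigma$ on the generators. By \eqref{triangle} it is convex across each ray, and so it is convex. If we include the directions of $x$, $y$ and $x+y$, we obtain $\sigma(x+y)\le\sigma(x)+\sigma(y)$ for all $x,y\in\Z^2$. Thus $\sigma$ extends to a seminorm.

\emph{Part \textup{(i)}.} By Lemma~\ref{global}, it suffices to treat one arc $\Gamma$ of $\partial(L\Lambda)$. We may assume that it is the graph of a convex function $\varphi$ on $[a,b]$, and, at the cost of a bounded error, that $a,b\in\Z$. The upper side is either $\{y\ge\varphi(s)\}$ or $\{y>\varphi(s)\}$. Let $y(s)$ be the height of its lowest site in the column $s$, and let $\tilde\varphi$ be the largest convex function on $[a,b]$ below these points.

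Then $\tilde\varphi$ is $1$-Lipschitz and piecewise linear with vertices in $\Z^2$, and $0\le\tilde\varphi-\varphi\le2$. By convexity, the upper sites are exactly those on or above its graph $\tilde\Gamma$. Apart from a bounded number of sites near the ends, $N_1(\tilde\Gamma)$ lies between $N_{1/2}(\Gamma)$ and $N_2(\Gamma)$. So $E(\Gamma)=E(\tilde\Gamma)+O(1)$ by Lemma~\ref{additive}(a).

The edges of $\tilde\Gamma$ are distinct integer vectors. At most $Ct^2$ of them have length at most $t$, and at most $CL/t$ are longer. With $t=L^{1/3}$ we see, as in \cite{Ja}, that there are $O(L^{2/3})$ edges. Lemmas~\ref{additive}(b) and~\ref{segment} show that $E(\tilde\Gamma)$ equals the $\sigma$-length of $\tilde\Gamma$ up to $O(L^{2/3})$. On each edge, $\varphi-\tilde\varphi$ is convex and bounded by $2$, so its total variation is at most $4$. Thus $\int|\varphi'-\tilde\varphi'|\,ds=O(L^{2/3})$. Since $\sigma$ is Lipschitz, the $\sigma$-lengths of $\Gamma$ and $\tilde\Gamma$ differ by $O(L^{2/3})$.

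\emph{Part \textup{(iii)}.} Up to a lattice translation, $P=\sum_{i=1}^n[0,z_i]$ with primitive vectors $z_i$, where repetitions are allowed. Thus $\Per_\sigma(P)=2\sum_i\sigma(z_i)$. Put $P_i=LP+\sum_{j\le i}[0,z_j]$. Every line parallel to $z_i$ that meets $P_{i-1}$ does so in a segment at least as long as $z_i$. Hence $Y=P_{i-1}\cap\Z^2$ satisfies the assumption of Lemma~\ref{sweep} with some $w\ge L$, and $Y\cup(Y+z_i)=P_i\cap\Z^2$. With Proposition~\ref{leading}(b) we get
\[
S((L+1)P)-S(LP)\ge\sum_if_{z_i}(L)\ge\Per_\sigma(P)-CL^{-2}.
\]
The sequence $S(LP)-L\Per_\sigma(P)$ is therefore non-decreasing up to summable errors. It is bounded by (ii), so it converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
Fix $\ell\ge1$, and cut each arc of $\partial(L\Lambda)$ into pieces that are graphs over intervals of length between $\ell$ and $2\ell$. There are $O(L/\ell)$ pieces $\Gamma$. Let $E'$ be defined like $E$, but for $\omega'$. By Lemmas~\ref{global} and~\ref{additive}(b), applied to both states,
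\[
|S'(L\Lambda)-S(L\Lambda)|\le\sum_\Gamma|E'(\Gamma)-E(\Gamma)|+C(L/\ell+1).
\]
Each summand involves only sets of diameter at most $C\ell$, of which there are finitely many up to translation. So the summands are bounded, and by \eqref{asym} they tend to zero as $\Gamma$ moves to infinity. The number of pieces that meet a fixed ball is bounded in $L$. Hence the sum is $o(L)$. We divide by $L$, let $L\to\infty$ and then $\ell\to\infty$, and use Theorem~\ref{main}(i).
\end{proof}

\section{Estimates from the spectral gap}\label{estimates}

In this section, $\omega$ is any gapped ground state, and (T) is not assumed. We first treat a buffer that is wider than the set it surrounds.

\begin{lemma}\label{thick}
If \textup{(A)} holds, there are $M\in\mathbb N$ and $C$ such that every square $Q$ of $\ell\times\ell$ sites satisfies
\[
I\big(Q:(Q^{+M\ell})^c\big)\le C.
\]
\end{lemma}

\begin{proof}
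We may assume that $\ell$ is large. Let $\Omega=\sum_i\sqrt{p_i}\,\xi_i\otimes\xi_i'$ be the Schmidt decomposition for $Q$, and put $\mathcal K=-\sum_i\ln p_i\,|\xi_i\rangle\langle\xi_i|$. Then $\omega(\mathcal K)=S(Q)\le4C_0\ell$. By \eqref{gap}, the variance of $\mathcal K$ is at most
\[
\frac1{2\Delta}\sum_Z\omega\big([\mathcal K,[h_Z,\mathcal K]]\big).
\]
The terms with $Z\subset Q$ vanish because $\mathcal K$ commutes with $\rho_Q$. There are $O(\ell)$ terms that cross $\partial Q$, and each is a sum of boundedly many products $a\otimes b$ of contractions. In terms of the matrix elements in the Schmidt bases, such a product contributes at most
\[
\sum_{i,j}\sqrt{p_ip_j}\,\ln^2(p_i/p_j)\,|a_{ij}b_{ij}|\le4\sum_{i,j}(p_i+p_j)|a_{ij}b_{ij}|\le8.
\]
So the variance is at most $C\ell$.

Let $\Pi$ be the projection onto the $\xi_i$ with $-\ln p_i\le S(Q)+\ell$. Its rank is at most $e^{(4C_0+1)\ell}$. By the inequalities of Chebyshev and Cauchy--Schwarz, $\pi=\omega(1-\Pi)\le C/\ell$ and $\omega(\mathcal K(1-\Pi))\le C$.

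Let $B$ be a finite set outside $Q^{+M\ell}$. Let $\rho_0,\rho_1$ be the normalized states on $Q\cup B$ after a measurement of $\Pi$, with probabilities $1-\pi$ and $\pi$. Record the outcome isometrically in two qubits on the side of $Q$. Discarding one qubit costs at most $2\ln2$, and conditioning on the other costs at most $\ln2$. Hence
\[
I(Q:B)\le3\ln2+I(Q:B)_{\rho_0}+\pi I(Q:B)_{\rho_1}.
\]
The last term is at most $2\pi S(Q)_{\rho_1}\le2\omega(\mathcal K(1-\Pi))\le C$. Applying Proposition~\ref{locality}(a) to the matrix units on the range of $\Pi$, we find
\[
\|\Pi(\rho_{Q\cup B}-\rho_Q\otimes\rho_B)\Pi\|_1\le C\ell^2e^{2(4C_0+1)\ell-\mu M\ell}.
\]
For large $M$, the state $\rho_0$ is thus within $Ce^{-\ell}$ of a product state. Continuity and exhaustion finish the proof.
\end{proof}

The next lemma does not use (A). We write $\delta(A,B)=\|\rho_{A\cup B}-\rho_A\otimes\rho_B\|_1$.

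\begin{lemma}\label{swap}
There are $C,c>0$, depending only on $q,R_0,\Delta$, such that the following holds. Let $A,A',B,B'$ and $D$ be as in Proposition~\ref{locality}(b), and suppose that $D\ge r$ on $A\cup B$. Then
\[
\delta(A,B)\le C\,e^{2I(A':B')-cr}\Big(1+\sum_{x\in A\cup B}e^{-\mu D(x)/2}\Big).
\]
\end{lemma}

\begin{proof}
Take two copies of the system. The vector $\Psi=\Omega\otimes\Omega$ is the ground state of the sum $H_2$ of the two Hamiltonians, with gap $\Delta$. Let $F$ be the unitary that exchanges the copies on $A'$, and put $\rho=\rho_{A'\cup B'}$.

The vectors $\Psi$ and $F\Psi$ purify $\rho\otimes\rho$ and $F(\rho\otimes\rho)F^*$. By Uhlmann's theorem, there is a contraction $U$ that commutes with all operators on the two copies of $A'\cup B'$, such that $W=UF$ satisfies
\[
\phi\coloneqq\langle\Psi,W\Psi\rangle\ge\tr\big[(\sqrt\rho\otimes\sqrt\rho)F(\sqrt\rho\otimes\sqrt\rho)F^*\big].
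\]
Let $\sqrt\rho=\sum_k\sqrt{\lambda_k}\,a_k\otimes b_k$ be the Schmidt decomposition for the Hilbert--Schmidt inner product, with $\lambda_1$ largest. The trace above equals $\sum_k\lambda_k^2$. Moreover, by Jensen's inequality in the eigenbases of $\rho$ and $\rho_{A'}\otimes\rho_{B'}$,
\[
\sqrt{\lambda_1}\ge\tr\big[\sqrt\rho\,(\sqrt{\rho_{A'}}\otimes\sqrt{\rho_{B'}})\big]\ge e^{-I(A':B')/2}.
\]
Hence $\phi\ge e^{-2I(A':B')}$.

Let $O$ be a contraction on the first copy of $A\cup B$, and put $O'=FOF^*$. Then
\[
\langle\Psi,O\Psi\rangle-\langle\Psi,O'\Psi\rangle=\tr[(\rho_{A\cup B}-\rho_A\otimes\rho_B)O].
\]
The restricted dynamics $\tau'$ of the doubled system commutes with conjugation by $F$, and it keeps operators inside $A'\cup B'$. So $W\tau_t'(O)=\tau_t'(O')W$. Proposition~\ref{locality}(b) for the doubled system gives
\[
\big|\langle\Psi,We^{itH_2}O\Psi\rangle-\langle\Psi,O'e^{-itH_2}W\Psi\rangle\big|\le Ce^{v|t|}\sum_xe^{-\mu D(x)}.
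\]
We integrate over $t$ against the centred Gaussian density of variance $s^2$. This replaces $e^{\pm itH_2}$ by $|\Psi\rangle\langle\Psi|$, up to an error $e^{-\Delta^2s^2/2}$ in norm. Therefore
\[
\phi\,\delta(A,B)\le2e^{-\Delta^2s^2/2}+Ce^{v^2s^2/2-\mu r/2}\sum_xe^{-\mu D(x)/2}.
\]
The choice $s^2=\mu r/(2v^2)$ proves the claim.
\end{proof}

For an $r$-box $J$, the set $\hat J=J^{+r}$ consists of $J$ and its eight neighbouring $r$-boxes. Define
\[
\eta(J)=\max_NI(J:\hat J^c|N),
\]
where $N$ runs over all unions of neighbours, including the empty one. If $N'$ is the union of the remaining neighbours, then
\begin{equation}\label{etaformula}
I(J:\hat J^c|N)=S(J\cup N)-S(N)+S(J\cup N')-S(N').
\end{equation}
The right side vanishes if $S(X)$ is replaced by a sum of fixed weights over the box edges in the boundary of $X$.

Let $U$ be a finite union of $r$-boxes other than $J$, and let the region $B$ be disjoint from $U$ and $\hat J$. With $N=U\cap\hat J$, strong subadditivity gives $S(J|U)\le S(J|N)$ and $S(J|U\cup B)\ge S(J|N\cup\hat J^c)$. Hence
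\begin{equation}\label{addbox}
I(U\cup J:B)\le I(U:B)+\eta(J).
\end{equation}

We can now carry out the induction over scales.

\begin{proposition}\label{criterion}
For all $\theta$ and $n$ there is an $\varepsilon>0$, and for each $r_0$ a constant $C$, with the following property. Let $A,B$ be $(\theta,V)$-separated, with $|V|\le n$ and $A$ finite, and put $R=\max_Ad_V$. Suppose that $\eta(J)\le\varepsilon r$ for all $r$-boxes $J\subset\{d_V\le3R\}$ with $r_0\le r\le R/4$. Then $I(A:B)\le C$.
\end{proposition}

\begin{proof}
By exhaustion we may assume that $B$ is finite. Put $K=10^4\theta^{-2}$. Throughout, $r$ and $s$ are powers of two. For $s\in\{r,2r\}$, let $A(r,s)$ be the union of all $s$-boxes that contain a site $y$ with
\[
|y-x|\le\sqrt{s\,d_V(x)}\quad\text{for some }x\in A\text{ with }d_V(x)\ge Kr.
\]
Put $A_r=A(r,r)$ and $A_r'=A(r,2r)$, and define $B_r$ and $B'_r$ in the same way. Both $A_r$ and $A_{2r}$ are contained in $A_r'$.

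For $x$ as above, the number $t=\sqrt{r\,d_V(x)}$ satisfies $100r\le t\le\theta d_V(x)/100$. The sites that $x$ contributes to $A_r$ lie within $t+r$ of $x$. Those that it contributes to $A_r'$ lie within $2t$ of $x$, and they include all sites within $\sqrt2\,t$. This has three consequences, which also hold with $A$ and $B$ exchanged.
\begin{enumerate}
\item If $A_r'$ and $B_r'$ are non-empty, then $\dist(A_r',B_r')\ge\theta Kr/2>4r$.
\item If $y\in A_r$ is contributed by $x$, then $\dist(y,A_r'^c)\ge t/3\ge\max\big(r,\sqrt{d_V(y)}/5\big)$.
\item The set $A_r'\setminus A_{2r}$ is a union of $2r$-boxes in $\{d_V\le3Kr\}$. Their number is at most $m=n(3K+1)^2$.
\end{enumerate}

Put $I_r=I(A_r:B_r)$ and $\delta_r=\delta(A_r,B_r)$. Both vanish if $Kr>R$. If $r\ge r_0$ and $Kr\le R$, the hypothesis applies to the boxes in (3). We add them one at a time, first to $A_{2r}$ and then to $B_{2r}$. By (1) and \eqref{addbox},
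\[
I(A_r':B_r')\le I_{2r}+4m\varepsilon r.
\]
Choose $\varepsilon=c/(16m)$, with $c$ from Lemma~\ref{swap}. By (2), the sum in that lemma is at most $2\sum_{y\in\Z^2}e^{-\mu\sqrt{d_V(y)}/10}\le Cn$. Hence
\begin{equation}\label{down1}
\delta_r\le C\exp(2I_{2r}-cr/2)\qquad(r\ge r_0).
\end{equation}

We need to return from $\delta_r$ to $I_r$ without a factor that depends on $|A|$. Fix $r$, and for $s\ge r$ put $\tilde A_s=A_r\cap A_{2r}\cap\dots\cap A_s$, and likewise $\tilde B_s$. Then
\[
I(\tilde A_s:\tilde B_s)-I(\tilde A_{2s}:\tilde B_{2s})
=I(\tilde A_s\setminus\tilde A_{2s}:\tilde B_s|\tilde A_{2s})+I(\tilde B_s\setminus\tilde B_{2s}:\tilde A_{2s}|\tilde B_{2s}).
\]
By (3), the two difference sets have at most $4ms^2$ sites each. The state on $\tilde A_s\cup\tilde B_s$ is within $\delta_s$ of a product state. By continuity, the right side is at most $Cs^2\sqrt{\delta_s}$. As $\tilde A_s$ is empty for large $s$, we obtain
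\begin{equation}\label{down2}
I_r\le C\sum_{s\ge r}s^2\sqrt{\delta_s}.
\end{equation}

Suppose that $r\ge r_0$ and $I_s\le1$ for all $s>r$. Then \eqref{down1} and \eqref{down2} give $I_r\le C\sum_{s\ge r}s^2e^{-cs/4}$. This is at most $1$ if $r\ge r_*$, where $r_*\ge r_0$ is a power of two that does not depend on $A$, $B$ or $V$. Downward induction yields $I_{r_*}\le1$. Finally, $A_{r_*}$ and $B_{r_*}$ contain all sites of $A$ and $B$ except those with $d_V<Kr_*$, and the number of these is bounded.
\end{proof}

\section{Proof of Proposition~\ref{leading} and Theorem~\ref{cones}}\label{last}

Let $\omega$ be as in Theorem~\ref{main}. A \emph{bar} is a rectangle of sites with sides parallel to the axes. We first show that a long thin bar shares little information per unit length with its distant surroundings.

\begin{lemma}\label{bars}
Fix $w$, and let $G_b$ be a horizontal or vertical bar of width $w$ and length $b$. Then
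\[
j(W)\coloneqq\limsup_{b\to\infty}\frac1b\,I\big(G_b:(G_b^{+W})^c\big)\longrightarrow0\qquad(W\to\infty).
\]
\end{lemma}

\begin{proof}
The function $j$ is non-increasing and bounded by $2w\ln q$. Fix $W$, let $\ell$ be large, and let $M$ be as in Lemma~\ref{thick}. Cut $G_b$ into blocks of length $(M+2)\ell$; the remainder is negligible as $b\to\infty$. In the $i$-th block, let $P_i$ be the initial part of length $\ell$. Let $G^i$ be the rest of the block, shortened by $W$ at both ends.

Put $B=(G_b^{+(M+1)\ell})^c$. We bound $I(G_b:B)$ by the chain rule, adding first all $P_i$, then all $G^i$, and then the remaining sites. By Lemma~\ref{thick}, each $P_i$ contributes at most $C$. Each $G^i$ contributes at most $I(G^i:((G^i)^{+W})^c)$. The remaining sites contribute at most $4wW\ln q$ per block. Hence, as $\ell\to\infty$,
\[
j((M+1)\ell)\le\frac{M+1}{M+2}\,j(W)+o(1).
\]
Letting $\ell\to\infty$ and then $W\to\infty$ shows that the limit of $j$ is zero.
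\end{proof}

\begin{proof}[Proof of Proposition~\ref{leading}(a)]
Put $\Phi=S-\Per_\sigma$.

\emph{Lower bound.} Fix $w$ and $W$, and let $r$ be large. For each box edge $e$ in the boundary of $X$, let $N_e$ be the bar of width $2w$ that is bisected by $e$ and ends at distance $w+W+1$ from both ends of $e$. Let $N_e^-$ and $N_e^+$ be its halves inside and outside $X$. Different bars are more than $W$ apart. By monotonicity and near additivity,
\[
2S(X)\ge I\Big(\bigcup_eN_e^-:\bigcup_eN_e^+\Big)\ge\sum_e\Big(I(N_e^-:N_e^+)-2I\big(N_e:(N_e^{+W})^c\big)\Big).
\]
If $e$ has direction $z$, its summand is at least $r\big(2f_z(w)-f_z(2w)-2j(W)\big)-o(r)$, where $j$ refers to the width $2w$. We choose first $w$ and then $W$ large. By \eqref{sigma} and Lemma~\ref{bars}, the bracket is then as close to $2\sigma(z)$ as we wish. There are at most $4k$ edges, so
\begin{equation}\label{lower}
\Phi(X)\ge-k\cdot o(r).
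\end{equation}

\emph{Upper bound for rectangles.} Let $Y$ be a rectangle made of one or two $r$-boxes, and put $p=(2M+6)r$. In the square $[0,np)^2$, let $X_1$ be a union of $n$ horizontal bars and $X_2$ a union of $n$ vertical bars, all of length $np$ and repeated with period $p$, such that $X_1\cap X_2$ consists of $n^2$ translates of $Y$. No box of $X_1\setminus X_2$ shares an edge with a box of $X_2\setminus X_1$. Therefore the perimeters of $X_1$ and $X_2$ have the same sum as those of their union and intersection, and strong subadditivity gives
\[
\Phi(X_1\cap X_2)\le\Phi(X_1)+\Phi(X_2)-\Phi(X_1\cup X_2).
\]
Let $n\to\infty$ with $r$ fixed. By subadditivity and $f_z\le2\sigma(z)$, we have $\Phi(X_i)\le o(n^2)$. By \eqref{lower}, $\Phi(X_1\cup X_2)\ge-Cn^2\cdot o(r)$. By Lemma~\ref{thick} and near additivity, $\Phi(X_1\cap X_2)\ge n^2(\Phi(Y)-C)$. Hence $\Phi(Y)\le o(r)$.

\emph{General upper bound.} Add the boxes $J$ of $X$ in lexicographic order. Let $N_J$ be the union of the left and the lower neighbour of $J$, as far as they belong to $X$. When $J$ is added, the entropy increases by at most $S(J|N_J)$, and the perimeter by exactly $\Per_\sigma(J\cup N_J)-\Per_\sigma(N_J)$. So
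\[
\Phi(X)\le\sum_J\big(\Phi(J\cup N_J)-\Phi(N_J)\big).
\]
By \eqref{lower}, it remains to show that $\Phi(J\cup N_J)\le o(r)$. This is known if $N_J$ has at most one box. If it has two boxes $J_1,J_2$, it follows from $\Phi(J\cup N_J)\le\Phi(J\cup J_1)+\Phi(J\cup J_2)-\Phi(J)$.
\end{proof}

By \eqref{etaformula} and Proposition~\ref{leading}(a), the state $\omega$ satisfies
\begin{equation}\label{sublinear}
\sup\{\eta(J):J\text{ an }r\text{-box}\}=o(r).
\end{equation}
The next lemma shows that such an estimate improves itself. It holds for every gapped ground state.

\begin{lemma}\label{boot}
There is an $\varepsilon>0$, and for each $r_0$ a constant $C_*$, with the following property. Let $J$ be an $r$-box, and suppose that $\eta(J')\le\varepsilon s$ for all $s$-boxes $J'\subset J^{+5r}$ with $r_0\le s\le r/2$. Then $\eta(J)\le C_*$.
\end{lemma}

\begin{proof}
Regard the nine boxes of $\hat J$ as real squares with corners in $(\Z+\frac12)^2$, and let $V$ be the set of their sixteen corners. Let $X$ be a union of some of these boxes. We apply Lemma~\ref{patch} with the patches $N_{1/2}(e)$, where $e$ runs over the edges in the boundary of $X$. All pairs that occur are $(\theta,V)$-separated with an absolute constant $\theta$, and one member of each pair lies in $\{d_V\le r\}$. Since $\{d_V\le3r\}\subset J^{+5r}$, Proposition~\ref{criterion} applies and gives
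\[
S(X)=\sum_eE(e,N_{1/2}(e))+O(1).
\]
The weight of an edge does not depend on $X$. Hence the sums cancel in \eqref{etaformula}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cones}]
By Proposition~\ref{criterion}, it suffices to know \eqref{sublinear} for the state in question. We have already proved it for $\omega$.

Now consider $\omega'$, and denote its function $\eta$ by $\eta'$. Take $\varepsilon$ from Lemma~\ref{boot} for $\omega'$. Choose $r_0$ such that $\eta(J)\le\varepsilon r/2$ for all $r$-boxes with $r\ge r_0$. Let $C_*$ be the corresponding constant for $\omega'$, and choose a power of two $r_1\ge\max(r_0,C_*/\varepsilon)$. By \eqref{asym} and \eqref{etaformula}, there is an $R_1$ such that $\eta'(J)\le\varepsilon r$ whenever $r_0\le r\le r_1$ and $\dist(J,0)\ge R_1$.

Call an $r$-box $J$ \emph{remote} if $\dist(J,0)\ge R_1+10r$. In this case, all boxes of side at most $r/2$ in $J^{+5r}$ are remote as well. By Lemma~\ref{boot} and induction on $r$, every remote box of side $r\ge r_1$ satisfies $\eta'(J)\le C_*\le\varepsilon r$.

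Let $J$ be an arbitrary box of side $r\ge2r_1$. Consider the maximal remote boxes of side at least $r_1$ that are contained in $J$. One of side $s<r$ lies within $R_1+22s$ of the origin, because the $2s$-box containing it is not remote. So there are boundedly many for each $s$, and they cover all but a bounded number of sites of $J$. Let $N$ be a union of neighbours of $J$. We add these boxes to $N$ in order of decreasing size, using \eqref{addbox} with $B=\hat J^c$, and then we add the remaining sites. This gives $\eta'(J)\le C\ln r$, which proves \eqref{sublinear} for $\omega'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{leading}(b)]
After a change of basis, we may assume $z=e_1$, and we write $f=f_{e_1}$. By \eqref{sublinear} and Lemma~\ref{boot}, $\eta$ is bounded by a constant $\eta_*\ge1$. Let $r$ be a large power of two and $w=8r$. Put $k=\lfloor cr/(40\eta_*)\rfloor$, with $c$ from Lemma~\ref{swap}.

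Consider first a horizontal bar $A$ of $r$-boxes with width $w$ and length $kr$. Let $B$ be a finite set outside $A^{+w}$. Put $A'=A^{+r}$, and let $B'$ be the complement of $A^{+2r}$ in a sufficiently large square. The set $A'$ consists of $10(k+2)$ boxes, so \eqref{addbox} gives $I(A':B')\le cr/4+C$. The sum in Lemma~\ref{swap} is bounded by a polynomial in $r$, uniformly in $B$. That lemma, continuity and exhaustion therefore show that
\[
I\big(A:(A^{+w})^c\big)\le C.
\]

Now let $G$ be a bar of width $w$ and length $b$ that consists of translates of $A$, alternating with gaps of length $w$. By the chain rule, each translate contributes at most $C$ to $I(G:(G^{+w})^c)$. By \eqref{addbox}, each gap then contributes at most $64\eta_*$. The period is $(k+8)r\ge r^2/C$, so
\[
\limsup_{b\to\infty}\frac1b\,I\big(G:(G^{+w})^c\big)\le Cw^{-2}.
\]
On the other hand, this mutual information equals $S(G)+S(G^{+w})-S(G^{+w}\setminus G)$. Up to $O(w^2)$ sites, $G^{+w}\setminus G$ is a union of two bars of width $w$. By subadditivity, the left side is thus at least $f(w)+f(3w)-2f(w)$. Since $f$ is non-decreasing, we obtain $f(2w)-f(w)\le Cw^{-2}$ for all large powers of two $w$. Summing over these powers proves the claim.
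\end{proof}

\appendix

\section{Proof of Corollary~\ref{cor}}\label{appA}

The inequality \eqref{gap} involves only local operators, so it passes to the limit. For squares, (A) follows directly from Proposition~\ref{openai}. On a torus the unique ground state is translation invariant, which gives (T). It remains to prove (A) in this case.

Apply the map $s\mapsto\dist(s,n\Z)$ to both coordinates. This folds the torus onto a square, is at most four-to-one, and does not increase distances. Regard the preimage of each point as one site. Where necessary, add decoupled spins in a fixed field to make the local dimension $q^4$. Proposition~\ref{openai} applies to the resulting system, with constants independent of $n$.

Place a fixed finite set $X$ near $(n/4,n/4)$. The preimage of its image is $X\cup Y$, where $Y$ consists of three mirror images at distance at least $n/4$ from $X$. The entropies on the torus satisfy
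\[
S_n(X)\le S_n(X\cup Y)+I_n(X:Y)\le C|\partial X|+I_n(X:Y).
\]
The last term tends to zero by clustering on the torus \cite{HK,NS} and continuity. \qed

\section{Lattice fermions}\label{appB}

Theorems~\ref{main}, \ref{stable} and~\ref{cones} remain true if each site carries finitely many fermionic modes, the terms $h_Z$ and the states are even, and \eqref{gap} holds for all local $O$, even or odd. We do not claim the analogue of Corollary~\ref{cor}, so (A) stays a hypothesis on $\omega$. Both (T) and (A) hold, for example, for the lattice Landau Hamiltonian with the Fermi energy in a gap. Indeed, its Fermi projection $\Pi$ has an exponentially decaying kernel, and $S(X)\le2\|1_X\Pi1_{X^c}\|_1\le C|\partial X|$.

The tensor product structure was used only in Section~\ref{prelim} and in Lemmas~\ref{thick} and~\ref{swap}. We describe the changes.

For strong subadditivity, the single-site bound, exhaustion and continuity, one can enumerate the sites so that every set which occurs, or its complement, is an interval. After the Jordan--Wigner transformation for this order, the marginal of an even state on an interval is its fermionic marginal. So these statements carry over, see also \cite{AM}. The rest of Proposition~\ref{facts} follows from them and from $S(X^c)=S(X)$.

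Proposition~\ref{locality}(a) holds for even and odd operators, and (b) holds for even $O$; see \cite{HK,NSY}. In Lemma~\ref{thick} we enumerate $Q$ first and $B$ second. Then $\mathcal K$ and $\Pi$ are even. A tensor product of operators on $Q$ and $B$ is a sum of at most four products of fermionic operators on these sets, so the proof is unchanged.

In Lemma~\ref{swap} we take the graded tensor product of the two copies. Let $F$ be the even unitary that maps the annihilation operators in $A'$ by $c_1\mapsto c_2$ and $c_2\mapsto-c_1$, where the index denotes the copy. Conjugation by $F$ commutes with $\tau'$, since the $h_Z$ are even. It suffices to consider even $O$. In the Schmidt decomposition of $\sqrt\rho$, we can choose $a_k$ and $b_k$ of equal, definite parity. For odd $a_k,b_k$, the sign in $F$ cancels the sign that arises from reordering the factors. The trace therefore again equals $\sum_k\lambda_k^2$, and the remainder of the proof applies as written.

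\end{document}
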